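\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\dn}{\operatorname{dn}}


\begin{document}

\title{\bf Complexity of minimal surfaces in spheres satisfying the Ricci condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the minimal surfaces in spheres that are locally isometric to a minimal surface in $S^3$. Lawson conjectured that they are direct sums of members of the associated family. We show that this holds exactly when the surface in $S^3$ is not of finite type. For non-flat metrics the conjecture is true in spheres of dimension at most six and for compact surfaces of genus at least two, and it is false in every odd dimension $n\geq 7$. We also determine all target dimensions that occur, construct real-parameter families of inequivalent counterexamples, and give an explicit complete one in $S^7$.
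\end{abstract}

\section{Introduction}

Two questions lie behind this paper: which minimal surfaces in spheres share a given metric, and how complicated an isometric map can become when its target dimension grows. Let $M$ be a simply connected surface with Gaussian curvature $K$, and let $g:M\to S^3$ be a minimal isometric immersion that is not totally geodesic. Where $K<1$, the metric satisfies the Ricci condition $\Delta\log(1-K)=4K$. Lawson \cite{L1} proved that this condition locally characterizes such metrics, and that $g$ belongs to an associated family $g_\theta$, $0\leq\theta<\pi$, of minimal isometric immersions to $S^3$. Each direct sum
\begin{equation}\label{standard}
c_1g_{\theta_1}\oplus\cdots\oplus c_mg_{\theta_m}:M\to S^{4m-1},\qquad 0\leq\theta_1<\cdots<\theta_m<\pi,
\end{equation}
with $c_l>0$ and $\sum c_l^2=1$, is again minimal and isometric. We call a map {\it standard} if it is congruent to such a sum, and {\it full} if its image lies in no hyperplane through the origin. In 1971 Lawson \cite{L2} solved the analogous classification problem in Euclidean space and proposed the following for spheres.

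\medskip
\noindent{\bf Lawson's conjecture.} {\it If $M$ is not flat, then every full minimal isometric immersion $f:M\to S^n$ is standard.}
\medskip

Flat metrics have to be excluded because of the examples of Kenmotsu \cite{K} and Bryant \cite{B}. Early partial results are due to Naka \cite{N} and Sakaki \cite{S1}, and Sakaki \cite{S2} settled the case $n=4$. Vlachos confirmed the conjecture for compact surfaces when $n\leq6$ \cite{V1}. He also confirmed it, in spheres of odd dimension or of dimension divisible by four, for exceptional surfaces, that is, surfaces all of whose higher Hopf differentials are holomorphic \cite{V2}. The conjecture is recorded as open in \cite{TV}, and we know of no later solution.

The second question has a long history for holomorphic isometries and proper maps (see \cite{C}, \cite{D}), and for minimal immersions of spheres \cite{dCW}. Our questions on target dimensions and inequivalent families follow the study by Xiao and Yuan \cite{XY} of holomorphic isometries from the ball to type IV domains. They write the isometry condition as an equality of two sums of squares, and a lemma of D'Angelo \cite{D} turns this equality into a constant unitary matrix. The matrix then yields a normal form, degree bounds and the least target dimension. A constant unitary matrix also arises here, from the sequence of Laplace transforms of $f$. This sequence is classical, and it appears in the theory of minimal surfaces in \cite{B} and \cite{BPW}. The new point is that the Ricci condition makes its Gram matrix invariant under a shift by four. No compactness and no assumption on the Hopf differentials of $f$ are needed.

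We prove in Section 3 that every full minimal isometric immersion $f:M\to S^n$ is an orthogonal sum of linear images of finitely many $g_\theta$. Section 4 contains a degree estimate that controls these linear maps by polynomial Killing fields. In Section 5 we obtain the complete classification and our main result, Theorem \ref{main}. It says that {\it all such $f$ are standard if and only if $g$ is not of finite type} (see Definition \ref{ft}). When $g$ is of finite type, there is an integer $\gamma\geq0$, equal to zero only for flat metrics, such that non-standard full immersions to $S^n$ exist precisely for odd $n\geq2\gamma+5$. They come in real-parameter families. In particular Lawson's conjecture is true for $n\leq6$, and full immersions to even-dimensional spheres never exist. In Section 6 we write down a counterexample in $S^7$ that can be checked by hand, and deduce that the conjecture is false for every odd $n\geq7$. We also show there that it fails on the universal cover of every non-flat minimal torus in $S^3$, and holds for all compact surfaces of nonzero Euler characteristic.

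\section{Preliminaries}

Throughout, $M$ and $g$ are as in the introduction, and $M$ is allowed to be flat. On $\mathbb{C}^{n+1}$ we write $x\cdot y$ for the bilinear product and $\langle x,y\rangle=x\cdot\bar y$. Two maps to $S^n$ are congruent if they differ by an element of $O(n+1)$.

The Hopf differential $Q$ of $g$ is holomorphic, and its zeros are the points where $K=1$. The immersion $g_\theta$ has a unit normal $N_\theta$ for which its Hopf differential is $e^{i\theta}Q$, and it is unique up to congruence \cite{L1}. We fix one for each $\theta$, with $g_{\theta+\pi}=g_\theta$ and $N_{\theta+\pi}=-N_\theta$. The {\it moving frame} of $g_\theta$ consists of $g_\theta$, the image under $dg_\theta$ of a fixed orthonormal tangent frame, and $N_\theta$.

We compute on the universal cover $M'$ of the connected set $\{K<1\}$. Identities between maps defined on $M$ extend from there by continuity. On $M'$ we have $Q=dz^2$, where $z$ is a coordinate near each point. Put $\partial=\partial/\partial z$ and write the metric as $2e^{2u}|dz|^2$. The Gauss equation reads
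\begin{equation}\label{gauss}
K=1-e^{-4u},\qquad 2\partial\dbar u=e^{-2u}-e^{2u}.
\end{equation}
A map $f$ to $\mathbb{R}^{n+1}$ is a minimal isometric immersion to $S^n$ if and only if
\begin{equation}\label{minimal}
\partial\dbar f=-e^{2u}f,\qquad f\cdot f=1,\qquad \partial f\cdot\partial f=0.
\end{equation}
These equations imply $|\partial f|=e^u$. Let $W$ be the space of complex functions $\psi$ on $M'$ with $\partial\dbar\psi=-e^{2u}\psi$. By elliptic regularity, $u$ and all elements of $W$ are real analytic.

\begin{definition}\label{ft}
The immersion $g$ is of finite type if there are constant matrices $\Xi_\theta\in\mathfrak{so}(4,\mathbb{C})$, $0\leq\theta<2\pi$, not all zero, whose entries in the moving frame of $g_\theta$ are Laurent polynomials in $e^{i\theta}$ of degree bounded on $M'$.
\end{definition}

Such a family is usually called a polynomial Killing field (cf. \cite{PS}, \cite{H}, \cite{BFPP}).

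For $j\in\mathbb{Z}$ set $w_j=0,u,0,-u$ according as $j\equiv0,1,2,3\pmod 4$, and set $r_j=e^{w_{j+1}-w_j}$. Then $w_{-j}=-w_j$ and $r_{-j-1}=r_j$. Moreover (\ref{gauss}) gives $2\partial\dbar w_j=r_j^2-r_{j-1}^2$ for all $j$. Consider the system
\begin{equation}\label{laplace}
\partial\psi_j=(\partial w_j)\psi_j+r_j\psi_{j+1},\qquad
\dbar\psi_j=-(\dbar w_j)\psi_j-r_{j-1}\psi_{j-1}\qquad(j\in\mathbb{Z}).
\end{equation}
Any one term of a solution determines the others. Since the coefficients have period four, $(\psi_{j+4})$ is a solution whenever $(\psi_j)$ is.

\begin{lemma}\label{seq}
The map $(\psi_j)\mapsto\psi_0$ is a bijection from the solutions of (\ref{laplace}) onto $W$. If $\psi_0$ is real, then $\psi_{-j}=(-1)^j\bar\psi_j$. If all $\psi_j$ vanish at one point, then $\psi_0\equiv0$.
\end{lemma}

\begin{proof}
Put $D_j=\partial-\partial w_j$ and $\bar D_j=\dbar+\dbar w_j$. Then
$$D_{j+1}(r_j\varphi)=r_jD_j\varphi,\qquad \bar D_j(r_j\varphi)=r_j\bar D_{j+1}\varphi,\qquad \bar D_jD_j+r_j^2=D_j\bar D_j+r_{j-1}^2.$$
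Call the last operator $L_j$, so that $W=\ker L_0$. Every solution of (\ref{laplace}) satisfies $L_j\psi_j=0$. Conversely, suppose $L_j\psi_j=0$. By the first two identities, $\psi_{j+1}=r_j^{-1}D_j\psi_j$ satisfies $\bar D_{j+1}\psi_{j+1}=-r_j\psi_j$, and hence $L_{j+1}\psi_{j+1}=0$. Likewise $\psi_{j-1}=-r_{j-1}^{-1}\bar D_j\psi_j$ satisfies $D_{j-1}\psi_{j-1}=r_{j-1}\psi_j$ and $L_{j-1}\psi_{j-1}=0$. Induction in both directions proves the first statement.

The sequence $(-1)^j\bar\psi_{-j}$ also solves (\ref{laplace}), which gives the second. By (\ref{laplace}), each derivative of $\psi_0$ is a linear combination of the $\psi_j$, so the third follows from analyticity.
\end{proof}

We apply the lemma to vector-valued maps componentwise. Let $(e_j^\theta)$ be the sequence of $g_\theta$, and write $\zeta=e^{2i\theta}$. Then
$$e^\theta_{-1}=-e^{-u}\dbar g_\theta,\qquad e^\theta_0=g_\theta,\qquad e^\theta_1=e^{-u}\partial g_\theta,\qquad e^\theta_{\pm2}=e^{\pm i\theta}N_\theta.$$
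Thus $e^\theta_2=\zeta e^\theta_{-2}$, and so $e^\theta_{j+4}=\zeta e^\theta_j$ for all $j$. Any four consecutive terms form a unitary basis of $\mathbb{C}^4$. Put
$$W_\theta=\{\psi\in W:\psi_4=\zeta\psi\}.$$
By Lemma \ref{seq}, an element of $W_\theta$ is determined by the values of $\psi_0,\dots,\psi_3$ at one point. Hence {\it the four components of $g_\theta$ form a basis of $W_\theta$}. The spaces $W_\theta$, $0\leq\theta<\pi$, are distinct eigenspaces of $\psi\mapsto\psi_4$, so their sum is direct.

If $(\psi_j)$ is a vector-valued solution of (\ref{laplace}) and $\Xi$ is a constant matrix, then $H_{jk}=\langle\Xi\psi_j,\psi_k\rangle$ satisfies
\begin{equation}\label{lax}
\begin{split}
\partial H_{jk}&=\partial(w_j-w_k)H_{jk}+r_jH_{j+1,k}-r_{k-1}H_{j,k-1},\\
\dbar H_{jk}&=\dbar(w_k-w_j)H_{jk}-r_{j-1}H_{j-1,k}+r_kH_{j,k+1}.
\end{split}
\end{equation}
If (\ref{laplace}) is written as $d\psi=\Omega\psi$ for the infinite column $\psi=(\psi_j)$, then (\ref{lax}) is the equation $dH=[\Omega,H]$.

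The $d$-th {\it diagonal} of a matrix $H=(H_{jk})_{j,k\in\mathbb{Z}}$ is the sequence $(H_{j,j+d})_j$. We call $H$ {\it periodic} if $H_{j+4,k+4}=H_{jk}$. Put
$$H^*_{jk}=\overline{H_{kj}},\qquad H^\tau_{jk}=(-1)^{j+k}H_{-k,-j}.$$
The map $H\mapsto H^*$ preserves (\ref{lax}). A periodic $H$ is called {\it symmetric} if $H^\tau=H$, {\it skew} if $H^\tau=-H$, and {\it traceless} if $\sum_{j=0}^3H_{j,j+4s}=0$ for all $s$. Each of these conditions can be checked one diagonal at a time. If $H_{jk}=\langle\Xi e^\theta_j,e^\theta_k\rangle$, then $H^\tau_{jk}=\langle\Xi^te^\theta_j,e^\theta_k\rangle$ by Lemma \ref{seq}. So in this case the three notions agree with the usual ones for $\Xi$.

\begin{lemma}\label{diag}
Let $H$ be a solution of (\ref{lax}) whose $(d-1)$-st diagonal vanishes. Then $e^{w_{j+d}-w_j}H_{j,j+d}$ does not depend on $j$. If $H$ is periodic, this function is a constant, and the constant is zero in each of the following cases:
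\begin{itemize}
\item $H$ is symmetric and $d$ is odd;
\item $H$ is skew and $d$ is even;
\item $H$ is traceless and $d\equiv0\pmod4$.
\end{itemize}
If instead the $(d+1)$-st diagonal vanishes, the same holds for $e^{w_j-w_{j+d}}H_{j,j+d}$.
\end{lemma}

\begin{proof}
In terms of $x^d_j=e^{w_{j+d}-w_j}H_{j,j+d}$, the system (\ref{lax}) becomes
\begin{align}
\partial x_j^d&=r_j^2x_{j+1}^{d-1}-r_{j+d-1}^2x_j^{d-1},\label{xa}\\
\dbar x_j^d&=2\dbar(w_{j+d}-w_j)\,x_j^d+x_j^{d+1}-x_{j-1}^{d+1}.\label{xb}
\end{align}
Equation (\ref{xb}) with $d-1$ in place of $d$ shows that $x^d_j=x$ does not depend on $j$, and (\ref{xa}) gives $\partial x=0$. If $H$ is periodic, summing (\ref{xb}) over four consecutive values of $j$ gives $\dbar x=0$.

From $H_{j,j+d}=xe^{w_j-w_{j+d}}$ and $w_{-j}=-w_j$ we get $H^\tau_{j,j+d}=(-1)^dH_{j,j+d}$. This settles the first two cases. In the third, $H_{j,j+d}=x$ for all $j$, so $4x=0$. The last assertion follows by considering $H^*$.
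\end{proof}

\section{Minimal isometric immersions from $M$ to $S^n$}

\subsection{Decomposition along the associated family}

\begin{theorem}\label{decomp}
Let $f:M\to S^n$ be a full minimal isometric immersion. Then $f$ is congruent to
\begin{equation}\label{form}
A_1g_{\theta_1}\oplus\cdots\oplus A_mg_{\theta_m},\qquad0\leq\theta_1<\cdots<\theta_m<\pi,
\end{equation}
where each $A_l$ is a real matrix with four columns and linearly independent rows.
\end{theorem}

\begin{proof}
Let $(f_j)$ be the sequence of $f$ and put $G_{jk}=\langle f_j,f_k\rangle$. This is a solution of (\ref{lax}).

\medskip
{\bf Claim 1:} $G_{jk}=\delta_{jk}$ whenever $|j-k|\leq2$.

\medskip
{\bf Proof of Claim 1:} The vectors $f_{-1}=-e^{-u}\dbar f$, $f_0=f$ and $f_1=e^{-u}\partial f$ are orthonormal by (\ref{minimal}). Suppose $f_{j-1},f_j,f_{j+1}$ are orthonormal everywhere. Apply the first equation of (\ref{lax}) successively to the entries $(j+1,j)$, $(j+1,j+1)$ and $(j+1,j+2)$. It gives in turn
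$$G_{j+2,j}=0,\qquad G_{j+2,j+1}=0,\qquad G_{j+2,j+2}=G_{j+1,j+1}=1.$$
So $f_j,f_{j+1},f_{j+2}$ are orthonormal. Induction and the relation $f_{-j}=(-1)^j\bar f_j$ prove the claim.

\medskip
{\bf Claim 2:} $G$ is periodic.

\medskip
{\bf Proof of Claim 2:} The matrix $H_{jk}=G_{j+4,k+4}-G_{jk}$ is Hermitian and solves (\ref{lax}). Its $0$-th diagonal vanishes by Claim 1. Suppose its $(d-1)$-st diagonal vanishes. By the first assertion of Lemma \ref{diag}, $H_{j,j+d}$ has period four in $j$. Therefore
$$G_{j+4s,\,j+d+4s}=G_{j,j+d}+sH_{j,j+d}\qquad\text{for all }s\geq0.$$
The left side has modulus at most $1$, because all $f_j$ are unit vectors. Hence $H_{j,j+d}=0$, and $H=0$ by induction on $d$.

\medskip
Fix $z_0\in M'$. If $c\cdot f_j(z_0)=0$ for all $j$, then $c\cdot f\equiv0$ by Lemma \ref{seq}, and so $c=0$ because $f$ is real and full. Thus the vectors $f_j(z_0)$ span $\mathbb{C}^{n+1}$. By Claim 2, the families $f_j(z_0)$ and $f_{j+4}(z_0)$ have the same Gram matrix. As in D'Angelo's lemma, there is a unitary matrix $U$ with $f_{j+4}(z_0)=Uf_j(z_0)$ for all $j$. The solution $(f_{j+4}-Uf_j)$ of (\ref{laplace}) vanishes at $z_0$. By Lemma \ref{seq},
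$$f_{j+4}=Uf_j\qquad\text{on }M'.$$

Taking complex conjugates gives $f_{-j-4}=\bar Uf_{-j}$, so $\bar U=U^{-1}$. Hence the real and imaginary parts of $U$ are commuting real symmetric matrices. After a real orthogonal change of coordinates, $U$ is diagonal. Let $e^{2i\theta_1},\dots,e^{2i\theta_m}$ be its distinct eigenvalues. The components of $f$ that belong to the $l$-th eigenvalue lie in $W_{\theta_l}$. They are real and linearly independent, so they form a vector $A_lg_{\theta_l}$ as stated.
\end{proof}

\subsection{Congruence and target dimension}

To a map (\ref{form}) we attach the pairs $(\theta_l,B_l)$, where $B_l=A_l^tA_l$. We call them the {\it data} of the map. Each $B_l$ is a nonzero positive semidefinite real $4\times4$ matrix, and any such matrices can occur.

\begin{proposition}\label{data}
Every map (\ref{form}) is full, and its target is $\mathbb{R}^{n+1}$ with $n+1=\sum_l\operatorname{rank}B_l$. Two such maps are congruent if and only if they have the same data. Write $B_l=a_lI+T_l$ with $\tr T_l=0$. Then the map is a minimal isometric immersion to $S^n$ if and only if $\sum a_l=1$ and
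\begin{equation}\label{relation}
\sum_{l}\langle T_le_j^{\theta_l},e_k^{\theta_l}\rangle=0\qquad\text{whenever }|j-k|\leq2.
\end{equation}
In that case it is standard if and only if all $T_l$ vanish.
\end{proposition}

\begin{proof}
Since the sum of the $W_\theta$ is direct, the components of (\ref{form}) are linearly independent. For the same reason, an orthogonal matrix carrying one such map to another matches their $W_\theta$-parts, and so preserves the data. Conversely, $B_l$ determines $A_l$ up to an orthogonal matrix on the left.

The Gram matrix of (\ref{form}) is $G_{jk}=\sum_l\langle B_le_j^{\theta_l},e_k^{\theta_l}\rangle$. By Claim 1 and (\ref{minimal}), the map is a minimal isometric immersion to $S^n$ if and only if $G_{jk}=\delta_{jk}$ for $|j-k|\leq2$. Since $\sum_{j=0}^3G_{jj}=4\sum a_l$, this is equivalent to $\sum a_l=1$ together with (\ref{relation}). Finally, the data of (\ref{standard}) are $(\theta_l,c_l^2I)$.
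\end{proof}

\section{Degree estimates}

In this section we solve (\ref{relation}). We work with an algebra of periodic difference operators, in the spirit of \cite{MM}.

Let $\A$ be the set of periodic solutions of (\ref{lax}) with only finitely many nonzero diagonals. It is an algebra under matrix multiplication. The shift $\Lambda_{jk}=\delta_{j+4,k}$ and its inverse lie in its center, and multiplication by $\Lambda$ raises the index of each diagonal by four. The lowest and the highest nonzero diagonal of an element will be called {\it extreme}. By Lemma \ref{diag}, no entry of an extreme diagonal vanishes anywhere. Consequently {\it $\A$ has no zero divisors}.

For $H\in\A$ the sequence $\varphi_j=\sum_kH_{jk}e_k^\theta$ solves (\ref{laplace}), and $\varphi_{j+4}=\zeta\varphi_j$. So the components of $\varphi_0$ lie in $W_\theta$, and $\varphi_j=\Xi_\theta(H)e_j^\theta$ for a constant matrix $\Xi_\theta(H)$. Equivalently,
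\begin{equation}\label{symbol}
\langle\Xi_\theta(H)e_j^\theta,e_k^\theta\rangle=\sum_sH_{j,k+4s}\,\zeta^s.
\end{equation}
Conversely, suppose constant matrices $\Xi_\theta$ are given for all but finitely many $\theta$, and that the functions $\langle\Xi_\theta e_j^\theta,e_k^\theta\rangle$, $0\leq j,k\leq3$, are Laurent polynomials in $\zeta$ of bounded degree. Then (\ref{symbol}) defines a unique periodic $H$, and comparing coefficients of $\zeta$ in (\ref{lax}) shows that $H\in\A$.

The map $H\mapsto\Xi_\theta(H)$ reverses products and sends $\Lambda$ to $\zeta I$. It takes $H^*$ to the adjoint and $H^\tau$ to the transpose of $\Xi_\theta(H)$. Let $\A_0\subset\A$ be the $\mathbb{C}[\Lambda^{\pm1}]$-module of symmetric traceless elements.

\begin{theorem}\label{generator}
Suppose $\A_0\neq0$. Then there are an integer $\gamma\geq0$ and an element $X\in\A_0$, with extreme diagonals of index $2$ and $4\gamma+2$, that have the following properties.
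\begin{itemize}
\item[(i)] Every element of $\A_0$ equals $q(\Lambda)X$ for a Laurent polynomial $q$.
\item[(ii)] For each $\theta$, the matrix $C_\theta=e^{-i(\gamma+1)\theta}\,\Xi_\theta(X)$ is real and symmetric, with eigenvalues $\mu_\theta,\mu_\theta,-\mu_\theta,-\mu_\theta$ for some $\mu_\theta>0$.
\item[(iii)] $\gamma=0$ if and only if $M$ is flat.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{diag}, the extreme diagonals of a nonzero element of $\A_0$ have index $\equiv2\pmod4$. Call the difference of the two indices the width. Choose a nonzero $X\in\A_0$ of least width $4\gamma$. After multiplying by a power of $\Lambda$, its lowest diagonal has index $2$.

Let $H\in\A_0$ be nonzero. By Lemma \ref{diag}, the lowest diagonal of $H$ equals that of $c\Lambda^sX$ for suitable $c$ and $s$. Then $H-c\Lambda^sX$ is zero or has smaller width than $H$. Repeating this step proves (i).

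The element $X^*\in\A_0$ has extreme diagonals of index $-4\gamma-2$ and $-2$. So $X^*=c\Lambda^{-\gamma-1}X$ by (i), and taking adjoints again gives $|c|=1$. Multiplying $X$ by a square root of $c$, we may assume $c=1$. As $\Xi_\theta(X)$ is symmetric, this says that $\overline{\Xi_\theta(X)}=\zeta^{-\gamma-1}\Xi_\theta(X)$. Thus $C_\theta$ is real.

Suppose $C_{\theta_0}=0$, and put $\zeta_0=e^{2i\theta_0}$. Then the matrices $\Xi_\theta(X)/(\zeta-\zeta_0)$ define an element $H\in\A_0$ with $X=(\Lambda-\zeta_0)H$. By (i), $\zeta-\zeta_0$ would be invertible among Laurent polynomials, which is absurd. So $C_\theta\neq0$ for all $\theta$.

\medskip
{\bf Claim:} $C_\theta^2$ is a scalar matrix.

\medskip
{\bf Proof of Claim:} The traceless part of $X^2$ belongs to $\A_0$. Hence $X^2=q_1(\Lambda)X+q_0(\Lambda)$ for Laurent polynomials $q_0,q_1$. Assume $q_1\neq0$, and take $\theta$ with $q_1(\zeta)\neq0$. The matrix $\Xi_\theta(X)$ is nonzero, diagonalizable and traceless. It therefore has exactly two distinct eigenvalues, and their sum is $q_1(\zeta)\neq0$. So their multiplicities are $1$ and $3$, and they equal $\frac32q_1(\zeta)$ and $-\frac12q_1(\zeta)$. It follows that
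$$\Big(X-\tfrac32q_1(\Lambda)\Big)\Big(X+\tfrac12q_1(\Lambda)\Big)=0.$$
Since $\A$ has no zero divisors, $X\in\mathbb{C}[\Lambda^{\pm1}]$. But $X$ is traceless and nonzero, a contradiction. This proves the claim, and (ii) follows.

\medskip
If $\gamma=0$, both parts of Lemma \ref{diag} apply to the only diagonal of $X$. Thus $X_{j,j+2}=ce^{w_j-w_{j+2}}=c'e^{w_{j+2}-w_j}$ with nonzero constants $c,c'$. Taking $j=0$ and $j=1$ gives $c=c'$ and $u=0$, so $M$ is flat. Conversely, if $u=0$, then $(\delta_{j+2,k})$ is an element of $\A_0$ of width zero.
\end{proof}

\begin{proposition}\label{equiv}
$\A_0\neq0$ if and only if $g$ is of finite type.
\end{proposition}

\begin{proof}
Write $\lambda=e^{i\theta}$. Let $\Xi_\theta$ be as in Definition \ref{ft}. The families $\Xi_\theta+\Xi_{\theta+\pi}$ and $\lambda(\Xi_\theta-\Xi_{\theta+\pi})$ are not both zero. Their entries in the frame $(e_j^\theta)$ are Laurent polynomials in $\zeta=\lambda^2$. So $\A$ contains a nonzero skew element $H$. By Lemma \ref{diag}, its lowest diagonal has odd index $d$. Then $H^2$ is symmetric, and its lowest diagonal has index $2d\equiv2\pmod4$. Hence the traceless part of $H^2$ is a nonzero element of $\A_0$.

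Conversely, let $X$ be as in Theorem \ref{generator}. The moving frame of $g_\theta$ satisfies $dF=F\alpha_\lambda$, where $\alpha_\lambda$ is a skew-symmetric matrix of $1$-forms that is a Laurent polynomial in $\lambda$. This system is integrable for $|\lambda|=1$, and hence for all $\lambda\in\mathbb{C}^*$. Let $F_\lambda:M'\to SO(4,\mathbb{C})$ be the solution with $F_\lambda(z_0)=I$. It is holomorphic in $\lambda$. The matrix $Y(z,\lambda)$ of $\Xi_\theta(X)$ in the moving frame is a Laurent polynomial in $\lambda$ of bounded degree. For all $\lambda\in\mathbb{C}^*$ it satisfies
$$Y(z,\lambda)=F_\lambda(z)^{-1}Y(z_0,\lambda)F_\lambda(z).$$
It is symmetric and traceless, and $Y^2$ is scalar and not identically zero.

Let $\mathfrak{so}(4,\mathbb{C})=\mathfrak g^+\oplus\mathfrak g^-$ be the splitting into simple ideals. The map $\xi\otimes\eta\mapsto\xi\eta$ identifies $\mathfrak g^+\otimes\mathfrak g^-$ equivariantly with the symmetric traceless matrices. In quaternionic bases, the traceless part of the square of an element is a nonzero constant times its $3\times3$ cofactor matrix. So $Y$ is a tensor of rank at most one. Since $\mathbb{C}[\lambda^{\pm1}]$ is a principal ideal domain, we can write $Y(z_0,\lambda)=\xi_0(\lambda)\otimes\eta_0(\lambda)$ with Laurent polynomials $\xi_0,\eta_0$.

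Put $\xi=F_\lambda^{-1}\xi_0F_\lambda$ and $\eta=F_\lambda^{-1}\eta_0F_\lambda$, so that $Y=\xi\otimes\eta$. Contracting the two $\mathfrak g^-$ factors of $Y\otimes Y$ shows that $\tr(\eta_0^2)\,\xi\otimes\xi$ is a Laurent polynomial in $\lambda$ of bounded degree. Here $\tr(\eta_0^2)\not\equiv0$, because $Y^2\not\equiv0$. The entries of $\xi$ are thus holomorphic on $\mathbb{C}^*$, with polynomial growth of bounded order at $0$ and $\infty$. So they are Laurent polynomials of bounded degree, and $g$ is of finite type.
\end{proof}

We can now prove the estimate that limits the solutions of (\ref{relation}).

\begin{theorem}\label{degree}
Let $m\geq1$, let $\theta_1,\dots,\theta_m\in[0,\pi)$ be distinct, and let $T_1,\dots,T_m$ be nonzero real symmetric traceless $4\times4$ matrices. Then (\ref{relation}) holds if and only if $g$ is of finite type and $T_l=t_lC_{\theta_l}$ for real numbers $t_l$ satisfying
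\begin{equation}\label{moments}
\sum_{l=1}^mt_l\,e^{i(2s-\gamma-1)\theta_l}=0,\qquad s=0,1,\dots,\gamma+1.
\end{equation}
In that case $m\geq\gamma+3$.
\end{theorem}

\begin{proof}
Put $\zeta_l=e^{2i\theta_l}$ and $R_{jk}=\sum_l\langle T_le_j^{\theta_l},e_k^{\theta_l}\rangle$. This is a periodic, Hermitian, symmetric and traceless solution of (\ref{lax}).

If $T_l=t_lC_{\theta_l}$, then (\ref{symbol}) gives
$$R_{jk}=\sum_s\Big(\sum_lt_le^{i(2s-\gamma-1)\theta_l}\Big)X_{j,k+4s}.$$
For $|j-k|\leq2$, the entry $X_{j,k+4s}$ vanishes unless $0\leq s\leq\gamma+1$. So (\ref{moments}) implies (\ref{relation}).

Now assume (\ref{relation}). By Lemma \ref{diag}, the diagonals of $R$ of index $3$, $4$ and $5$ vanish in turn. Since $R$ is Hermitian, $R=R^++R^-$, where $R^+$ contains the diagonals of index $\geq6$ and $R^-$ those of index $\leq-6$. Each equation in (\ref{lax}) involves only two adjacent diagonals. Hence $R^+$ is itself a solution.

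Let $p(\zeta)=\prod_l(1-\zeta/\zeta_l)$. The shift $\Lambda$ multiplies the $l$-th summand of $R$ by $\zeta_l$, so $p(\Lambda)R=0$. Therefore
$$H:=p(\Lambda)R^+=-p(\Lambda)R^-$$
has nonzero diagonals only with index between $6$ and $4m-6$. In particular $H\in\A_0$.

Let $0\leq j,k\leq3$. Then $R^+_{j,k+4s}$ equals $R_{j,k+4s}$ for $s\geq0$ and is zero for $s<0$. Summing geometric series, we find
$$\sum_sH_{j,k+4s}\,\zeta^s=p(\zeta)\sum_l\frac{\langle T_le_j^{\theta_l},e_k^{\theta_l}\rangle}{1-\zeta/\zeta_l}.$$
Evaluating at $\zeta=\zeta_l$ gives
\begin{equation}\label{residue}
\Xi_{\theta_l}(H)=-\zeta_l\,p'(\zeta_l)\,T_l.
\end{equation}
Thus $H\neq0$, and $g$ is of finite type by Proposition \ref{equiv}.

By Theorem \ref{generator}, $H=q(\Lambda)X$. Comparing extreme diagonals shows that all exponents of $q$ lie between $1$ and $m-\gamma-2$. As $q\neq0$, we get $m\geq\gamma+3$. By (\ref{residue}) we have $T_l=t_lC_{\theta_l}$ with
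$$t_l\,e^{-i(\gamma+1)\theta_l}=-\frac{q(\zeta_l)}{\zeta_l\,p'(\zeta_l)}.$$
Here $t_l$ is real, because $T_l$ and $C_{\theta_l}\neq0$ are real. For $0\leq s\leq\gamma+1$, the function $\zeta^{s-1}q(\zeta)$ is a polynomial of degree at most $m-2$. So the residues of $\zeta^{s-1}q(\zeta)/p(\zeta)$ add up to zero, which is (\ref{moments}).
\end{proof}

\section{Inequivalent families of minimal isometric immersions}

Theorem \ref{decomp}, Proposition \ref{data} and Theorem \ref{degree}, the last applied to the nonzero $T_l$, combine to give the classification.

\begin{theorem}\label{class}
If $g$ is not of finite type, every full minimal isometric immersion from $M$ to a sphere is standard. If $g$ is of finite type, the congruence classes of such immersions correspond bijectively to the finite lists $(\theta_l,a_l,t_l)_{1\leq l\leq m}$ of real numbers that satisfy (\ref{moments}) and
$$0\leq\theta_1<\cdots<\theta_m<\pi,\qquad a_l>0,\qquad\sum_la_l=1,\qquad\mu_{\theta_l}|t_l|\leq a_l.$$
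The corresponding immersion is (\ref{form}) with $A_l^tA_l=a_lI+t_lC_{\theta_l}$. It is standard if and only if all $t_l$ vanish.
\end{theorem}

We call two immersions {\it equivalent} if they become congruent after one of them is composed with an isometry of $M$.

\begin{theorem}\label{main}
Let $M$ be simply connected, and let $g:M\to S^3$ be a minimal isometric immersion that is not totally geodesic.
\begin{itemize}
\item[(1)] All full minimal isometric immersions from $M$ to spheres are standard if and only if $g$ is not of finite type.
\item[(2)] Suppose $g$ is of finite type. A non-standard full minimal isometric immersion $M\to S^n$ exists if and only if $n$ is odd and $n\geq2\gamma+5$.
\item[(3)] For each $n$ as in (2), there is a real-parameter family of mutually inequivalent such immersions.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose $g$ is of finite type, and let $f:M\to S^n$ be non-standard and full. By Theorem \ref{generator}(ii), each matrix $a_lI+t_lC_{\theta_l}$ has rank $2$ or $4$. By Theorem \ref{degree}, there are at least $\gamma+3$ of them. Proposition \ref{data} now shows that $n+1$ is even and at least $2\gamma+6$.

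Conversely, let $n=2m-1$ with $m\geq\gamma+3$, and choose any distinct $\theta_1,\dots,\theta_m\in[0,\pi)$. The system (\ref{moments}) is invariant under complex conjugation. Any $\gamma+2$ of its columns are independent, since up to nonzero factors they form a Vandermonde matrix. Its real solutions therefore form a space of dimension $m-\gamma-2\geq1$ that lies in no coordinate hyperplane. Take a solution with all $t_l\neq0$, scaled so that $\sum\mu_{\theta_l}|t_l|=1$, and put $a_l=\mu_{\theta_l}|t_l|$. Every matrix $a_lI+t_lC_{\theta_l}$ then has rank $2$. Theorem \ref{class} yields a non-standard full immersion to $S^n$. This proves (2). Together with Theorem \ref{class} it also proves (1).

An isometry $\sigma$ of $M$ pulls $Q$ back to a unimodular multiple of $Q$ or of $\bar Q$. So $g_\theta\circ\sigma$ is congruent to $g_{\theta_0\pm\theta}$, where $\theta_0$ and the sign depend only on $\sigma$. By Proposition \ref{data}, the set $\{e^{2i\theta_l}\}$, up to rotations and reflections of the circle, is an invariant of the equivalence class. Fix $\theta_1,\dots,\theta_{m-1}$ and let $\theta_m$ vary in a suitable small interval. The immersions just constructed are then mutually inequivalent, which proves (3).
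\end{proof}

\begin{corollary}\label{low}
There is no full minimal isometric immersion from $M$ to a sphere of even dimension. If $M$ is not flat, there is none to $S^5$ either. Hence Lawson's conjecture holds for $n\leq6$.
\end{corollary}

\begin{proof}
Standard immersions have $n\equiv3\pmod4$. Non-standard ones have $n$ odd and $n\geq2\gamma+5$, and $\gamma\geq1$ when $M$ is not flat.
\end{proof}

For flat $M$ we have $\gamma=0$, and Theorem \ref{class} recovers the flat minimal surfaces of \cite{K} and \cite{B}.

\section{Examples}

\subsection{A counterexample in $S^7$}

The example below is built from solutions of Lam\'e's equation. Such solutions were used in \cite{P} to construct minimal tori in $S^5$.

Let $\sn,\cn,\dn$ be the Jacobi elliptic functions of $x$ with modulus $k^2=7/16$. Put
$$V=\dn^2,\qquad P(t)=t(t-1)\Big(t-\frac9{16}\Big).$$
Then $\frac9{16}\leq V\leq1$, $\cn^2=\frac{16}7\big(V-\frac9{16}\big)$ and $V'^2=-4P(V)$. Let $M$ be $\mathbb{R}^2$ with the complete metric $V(x)(dx^2+dy^2)$. Its curvature $K=1-\frac9{16}V^{-2}$ is not constant. The map
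$$g=\big(\cn\cdot e^{iy},\ \sn\cdot e^{3iy/4}\big):M\to S^3\subset\mathbb{C}^2$$
is a minimal isometric immersion. It parametrizes Lawson's ruled surface $\tau_{4,3}$ \cite{L1}. Define
$$\rho=\frac{21}{16}-V,\qquad\psi(x)=\sqrt{\rho(x)}\,\exp\Big(\frac{3\sqrt{35}\,i}{32}\int_0^x\frac{dt}{\rho(t)}\Big).$$

\begin{theorem}\label{example}
The map $f:M\to\mathbb{C}^4=\mathbb{R}^8$ given by
$$f=\left(\sqrt{\tfrac{80}{189}}\,\dn\cdot e^{5iy/4},\ \sqrt{\tfrac7{27}}\,\cn\cdot e^{iy},\ \sqrt{\tfrac{32}{63}}\,\psi\,e^{iy/2},\ \sqrt{\tfrac{32}{63}}\,\bar\psi\,e^{iy/2}\right)$$
is a full minimal isometric immersion to $S^7$ that is not standard. Moreover, Lawson's conjecture fails for this $M$ in $S^n$ for every odd $n\geq7$.
\end{theorem}

\begin{proof}
The Jacobi functions satisfy $\dn''=(\frac{25}{16}-2V)\dn$ and $\cn''=(1-2V)\cn$. We also have $\rho'^2=-4P(V)$, $\rho''=2P'(V)$ and $(3\sqrt{35}/32)^2=P(21/16)$. Expanding $P(21/16)=P(V+\rho)$ in powers of $\rho$, we get
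$$\frac{\psi''}{\psi}=\frac{\rho P'(V)+P(V)-P(V+\rho)}{\rho^2}=-\frac12P''(V)-\rho=\frac14-2V.$$
Hence $f_{xx}+f_{yy}=-2Vf$. Next,
\begin{align*}
|f|^2&=\frac{80}{189}V+\frac{16}{27}\Big(V-\frac9{16}\Big)+\frac{64}{63}\Big(\frac{21}{16}-V\Big)=1,\\
|f_y|^2&=\frac{125}{189}V+\frac{16}{27}\Big(V-\frac9{16}\Big)+\frac{16}{63}\Big(\frac{21}{16}-V\Big)=V.
\end{align*}
Applying the flat Laplacian to $|f|^2=1$ gives $|f_x|^2+|f_y|^2=2V$, so $|f_x|^2=V$. The first two entries of $f$ contribute nothing to the real inner product of $f_x$ and $f_y$, and the contributions of the last two cancel. Thus $f$ is a minimal isometric immersion to $S^7$. It is full, because the frequencies $\frac54,1,\frac12$ are distinct and $\psi,\bar\psi$ are linearly independent.

If $f$ were standard, the complex span of its real components would be a direct sum of spaces $W_\theta$. This span contains $\cn\cdot e^{iy}\in W_0$. So it would contain all of $W_0$, and in particular $\sn\cdot e^{3iy/4}$. But the frequency $\frac34$ does not occur in $f$. Hence $f$ is not standard.

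By Theorem \ref{main}, $g$ is of finite type and $2\gamma+5\leq7$. The last assertion now follows from the same theorem.
\end{proof}

The map $f$ has period $8\pi$ in $y$, so it defines a complete minimal cylinder in $S^7$. By Corollary \ref{low}, seven is the least dimension in which a counterexample can occur.

\subsection{Tori}

We use the theorem of Pinkall--Sterling and Hitchin (\cite{PS}, \cite{H}; see also \cite{BFPP}): if $u$ is a doubly periodic solution of (\ref{gauss}) on $\mathbb{C}$, then the corresponding minimal surface in $S^3$ is of finite type. The Hopf differential of a minimal torus in $S^3$ is $dz^2$ in a flat coordinate, so this applies to its universal cover. Theorem \ref{main} gives the following.

\begin{corollary}
Let $M$ be the universal cover of a non-flat minimal torus in $S^3$. Then Lawson's conjecture fails for $M$ in $S^n$ for all sufficiently large odd $n$.
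\end{corollary}

\begin{remark}
Lawson's conjecture is a local statement, and the immersions in this corollary are defined on the universal cover. We do not decide whether a non-flat, non-standard immersion can close up to a compact torus or Klein bottle. By Theorem \ref{class}, this is a period problem for the finitely many summands in (\ref{form}).
\end{remark}

\subsection{Umbilics and compact surfaces}

\begin{theorem}
Suppose $\sup K=1$ or $\inf K=-\infty$ on $M$. Then every full minimal isometric immersion from $M$ to a sphere is standard. This applies when $g$ has an umbilic, and in particular when $M$ is the universal cover of a compact Riemannian surface of nonzero Euler characteristic.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, it suffices to show that $g$ is not of finite type. Suppose it is, and let $X$ be as in Theorem \ref{generator}. Evaluating (\ref{symbol}) at one point shows that the constant matrices $\Xi_\theta(X)$ are bounded in $\theta$. Since the $e_j^\theta$ are unit vectors, the left side of (\ref{symbol}) is bounded on $M'$, uniformly in $\theta$. Hence so are its Fourier coefficients $X_{jk}$.

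By Lemma \ref{diag}, $X_{13}=ce^{2u}$ and $X_{35}=ce^{-2u}$ with $c\neq0$. So $u$ is bounded, and $1-K=e^{-4u}$ lies between two positive constants on the dense set $\{K<1\}$. This contradicts the hypothesis.

Finally, if $g$ has no umbilic, then $\sqrt{1-K}$ times the metric of $M$ is a flat metric. It descends to every quotient of $M$ by isometries, so a compact quotient has Euler characteristic zero.
\end{proof}

\end{document}
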